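\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\ZZ{{\bf Z}}
\def\NN{{\bf N}}
\def\RR{{\bf R}}
\def\CC{{\bf C}}
\def\QQ{{\bf Q}}
\def\HH{{\bf H}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\ii{{\rm i}}
\def\st{{\rm st}}
\def\Spec{\operatorname{Spec}}
\def\age{\operatorname{age}}
\def\la{\langle}
\def\ra{\rangle}
\def\pf{\noindent{\em Proof.} }
\def\epf{\hfill$\Box$\smallskip}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\title{String Cohomology Ring of a Variety with Toroidal Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

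\begin{abstract}
Borisov proved Poincar\'e duality for the quotient of the semigroup ring of a graded cone by an explicit regular sequence, and conjectured that this quotient is the local string cohomology of a toroidal singularity. We extend his theorem to every variety with Gorenstein toroidal singularities and a nondegenerate consistent choice of his coefficients: the quotients are the stalks of a self-dual commutative algebra in the derived category. For a complete variety we obtain a ring with Poincar\'e duality and a pure Hodge decomposition, whose Hodge numbers are the stringy ones. An example shows that the hypothesis on the coefficients cannot be dropped.
\end{abstract}

\section{Introduction}

Batyrev and Dais \cite{BD} attached Hodge numbers to a variety $X$ with Gorenstein toroidal singularities and predicted a cohomology theory behind them. Borisov \cite{Bor} proposed its local part. He showed that a sequence $Z$, depending on generic numbers $a_i$, is regular in the semigroup ring $R$ of a graded cone, and that $R/ZR$ satisfies a form of Poincar\'e duality. He conjectured that $R/ZR$ is the local string cohomology. A consistent choice of the $a_i$ along $X$ organizes these rings into a sheaf $\cA$, but he observed that $H^*(X,\cA)$ need not be pure, and the global problem was left open.

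Our main result, Theorem \ref{main}, is the global form of Borisov's theorem. For every $X$ and every nondegenerate consistent choice of the $a_i$, we construct a Verdier self-dual commutative algebra $\cS$ in the derived category of $X$ whose cohomology sheaf is $\cA$. Its hypercohomology $H^*_\st(X)$ is a ring with Poincar\'e duality. For complete $X$ this ring has a pure Hodge decomposition, and its Hodge numbers are the stringy Hodge numbers of \cite{Bat}. For affine toric $X$ one gets back Borisov's theorem, which we use as an input. We do not assume a crepant resolution, a global toroidal boundary, or trivial monodromy along the strata. The conjecture of \cite{Bor} was stated informally. We prove its cohomological content and make no claim about conformal field theory.

Section 2 replaces $X$ by a smooth Artin stack. Section 3 studies twisted sectors of this stack, and Section 4 assembles them into a resolution of $\cS$. The main theorem is proved in Section 5. The last section compares $H^*_\st(X)$ with the cohomology of orbifolds and crepant resolutions, and shows that some hypothesis on the $a_i$ is necessary.

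The closest earlier work is by Borisov and Mavlyutov \cite{BM}. Under restrictions on the strata, they proposed a sum of intersection cohomology groups as the string cohomology vector space and checked its dimension. We derive their formula from $\cS$, which also supplies a product. Products were known for orbifolds \cite{CR}, and through vertex algebras in the setting of toric mirror symmetry \cite{Bor2,Bor3}. For all log terminal varieties, Huang, Satriano and Usatine \cite{HSU} recover the stringy $E$-function from mixed Hodge structures attached to Artin stacks. A pure theory cannot exist in that generality, because stringy Hodge numbers can be negative \cite{SU}.

Several ideas are borrowed. Our stack is a version of those in \cite{Sat,GS}, and the mapping stacks follow \cite{HL}. The operations on twisted sectors are modelled on orbifold products \cite{BCS,GHK} and on cohomological Hall algebras \cite{KS}. The resolution is a geometric form of the cellular resolutions of \cite{BS}, and the relations it imposes resemble Batyrev's quantum relations \cite{Bat2}. Purity rests on a theorem of Kinjo \cite{Kin}.

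\section{Toroidal Singularities and Cox Stacks}

Let $N$ and $M$ be dual lattices of rank $r$, and let $K\subset N_\RR$ be a pointed rational polyhedral cone of dimension $r$. Suppose that $K$ is graded, so that some $\deg\in M$ equals $1$ on the primitive generators of its rays. Choose distinct lattice points $e_1,\dots,e_d\in K$ of degree one that include these generators. They give an embedding $M\subset\ZZ^d$. Put $R=\CC[K\cap N]$, and let $R^{open}$ be the ideal spanned by the monomials in the interior $K^{open}$. For $a\in\CC^d$, let $Z$ be the ideal generated by
$$Z_m=\sum_i\la m,e_i\ra\,{\rm e}^{2\pi\ii a_i}x^{e_i},\qquad m\in M.$$
We call $a$ {\em nondegenerate} if a basis of $M$ gives a regular sequence on $R$. Changing $a$ by an element of $M_\CC$ only rescales the monomials.

\begin{prop}\label{local}
{\rm (\cite[Section 3]{Bor}) A generic $a$ is nondegenerate. For nondegenerate $a$, the Hilbert series of $R/ZR$ is $S_K(t)=(1-t)^r\sum_{n\in K\cap N}t^{\deg n}$, a polynomial of degree less than $r$ if $r>0$. Multiplication gives a perfect pairing
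$$R/ZR\ \times\ R^{open}/ZR^{open}\to(R^{open}/ZR^{open})_r\cong\CC.$$}
\end{prop}

The last two assertions are stated in \cite{Bor} for generic $a$. They hold for all nondegenerate $a$, because $R$ is Cohen--Macaulay with canonical module $R^{open}$.

Let $U_K=\Spec\CC[K^\vee\cap M]$, with torus fixed point $0$. From now on $X$ is an irreducible complex variety of dimension $r$ with Gorenstein toroidal singularities. This means that each germ $(X,x)$ is analytically isomorphic to some $(U_K,0)$. We absorb smooth factors into $K$, which does not affect $R/ZR$. By Artin approximation the two germs have a common \'etale neighborhood $U$, which we call a {\em chart} at $x$. We shrink $U$ so that the preimages of the orbit closures of $U_K$ are irreducible. Then exactly one divisor over $U$ lies above each toric divisor over $U_K$.

Fix any set $\cE$ of crepant exceptional divisors over $X$. The crepant exceptional divisors over $U_K$ correspond to the lattice points of degree one that do not generate rays of $K$. So in each chart, $\cE$ and the rays select points $e_1,\dots,e_d$ as above. Let $V=\CC^d$, with coordinates $z_i$. Let $G\subset(\CC^*)^d$ be the subgroup with character group $\hat G=\ZZ^d/M$, and let $\chi_i\in\hat G$ be its weights on $V$. Then $V/\!/G=U_K$.

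\begin{prop}\label{stack}
{\rm There is a smooth Artin stack $\cX$ with a good moduli space morphism $\pi:\cX\to X$ which in every chart is the pullback of $[V/G]\to U_K$.}
\end{prop}

\pf Take a resolution of $X$ on which $\cE$ appears, and delete the other exceptional divisors to obtain $X^+$. Let $U\to X$ be \'etale. For a divisor $D$ on $U\times_XX^+$, denote by $\cO(D)$ the direct image of its sheaf on $U$. To a finite family $D_1,\dots,D_l$ we attach the stack
$$\Bigl[\Spec_U\bigoplus_{k\in\ZZ^l}\cO\bigl(\textstyle\sum k_iD_i\bigr)\Big/(\CC^*)^l\Bigr].$$
Call the family generating if, \'etale locally on $U$, every divisor is linearly equivalent to a combination of its members. Adding a divisor to a generating family locally replaces the algebra by a Laurent polynomial ring over it. So the forgetful map of stacks is an isomorphism. Forgetful maps compose, and any finite collection of generating families can be compared through their union. Hence these stacks glue.

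In a chart, the toric divisors $D_1,\dots,D_d$ attached to the $e_i$ form a generating family. Indeed, over a small Stein neighborhood of a point, a toric resolution has Picard group equal to $H^2(\,\cdot\,,\ZZ)$, which is spanned by toric divisors. So every Weil divisor is locally a toric divisor plus a Cartier divisor. The algebra of this family has a basis of pairs $(m,k)$ with $\la m,e_i\ra+k_i\ge0$ for all $i$. It is therefore $\CC[z_1,\dots,z_d]\otimes\CC[M]$, and the quotient stack is $[V/G]$. \epf

The proof only used that the members of $\cE$ are toric in every chart. It also shows that a divisor on $X^+$ defines a line bundle on $\cX$.

In a chart at $x$, the group $G$ is the stabilizer of the unique closed point of $\pi^{-1}(x)$, and the nonzero $\chi_i$ are the nonzero weights of the tangent space there. So $\hat G$ and the $\chi_i$, and hence $K$ and the $e_i$, depend only on $x$, up to order. We have $\chi_i=0$ exactly when $e_i$ splits off a smooth factor of $U_K$. Write $U_K=U_{K_0}\times\CC^s$, where $s$ is the number of zero weights. Points outside $\{0\}\times\CC^s$ have fewer nonzero weights. The level sets of the number of nonzero weights are thus smooth and locally closed. Their connected components $X_\alpha$ are the {\em strata} of $X$. Along a stratum, $X$ and $\cX$ are locally products.

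Scaling of $V$ contracts the fiber $\pi^{-1}(x)$ to $BG$. So the sheaf $\cK=R^2\pi_*\CC$ has stalk $\CC^d/M_\CC$ at $x$. Passing to a nearby point in the orbit of a face $\theta\subset K$ forgets the $a_i$ with $e_i\notin\theta$.

\begin{dfn}
{\rm A {\em consistent choice of coefficients} is a section $a\in H^0(X,\cK)$. It is {\em nondegenerate} if it is so at every point.}
\end{dfn}

A consistent choice of numbers in the sense of \cite[Section 4]{Bor} gives such a section. In a chart, Borisov's sheaf $\cA=\bigoplus_j\cA^j$ has stalks $R/ZR$, and passing to the orbit of $\theta$ kills the $x^n$ with $n\notin\theta$. Our construction will show in particular that these local sheaves glue.

\section{Twisted Sectors}

All functors on sheaves are derived. For a stack $\cY$ over $X$, let $\HH(\cY)$ be the direct image of $\CC_\cY$ on $X$. A finite unramified map $i:\cY\to\cY'$ of smooth stacks over $X$, of codimension $c$, has a Gysin morphism $i_*:\HH(\cY)\to\HH(\cY')[2c]$. Functoriality, the projection formula and the excess intersection formula hold for these morphisms in the derived category. Indeed, by adjunction, base change and the Thom isomorphism, each becomes the usual identity of cohomology classes on a smooth stack. We write such identities as if the complexes had elements.

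Let $A$ be a finitely generated abelian group, and let $C\subset A$ be a finitely generated submonoid with no nonzero invertible elements. Put
$$\Theta=[\Spec\CC[C]/\Spec\CC[A]],\qquad \cX(A,C)={\rm Map}(\Theta,\cX).$$
The invariant functions on $\Spec\CC[C]$ are constant, so $\cX(A,C)$ is a stack over $X$. A homomorphism $\phi:A\to A'$ with $\phi(C)\subset C'$ induces a map $\cX(A,C)\to\cX(A',C')$.

\begin{prop}\label{map}
{\rm In a chart,
$$\cX(A,C)=\coprod_{\rho:\hat G\to A}[V^{\rho,C}/G],\qquad V^{\rho,C}=\{z_i=0\ \mbox{whenever}\ \rho(\chi_i)\notin C\},$$
and the above maps are given by inclusions of subspaces. Restriction from $\cX(A,C)$ to $\cX(A,0)$ is an isomorphism on $\HH$.}
\end{prop}

\pf Let $S$ be a connected scheme. By the graded Nakayama lemma, a line bundle on $S\times\Theta$ is a line bundle on $S$ twisted by an element of $A$, and its automorphisms come from $S$. So a $G$-torsor on $S\times\Theta$ is a $G$-torsor on $S$ together with a homomorphism $\rho$. The coordinate $z_i$ becomes a section of a line bundle on $S$ if $\rho(\chi_i)\in C$, and is zero otherwise. This gives the description.

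Since $C$ has no nonzero invertible elements, a $G$-invariant monomial on $V^{\rho,C}$ involves only coordinates with $\rho(\chi_i)=0$. Thus $V^{\rho,C}\to V^{\rho,0}$ is a vector bundle compatible with the maps to $U_K$, and the last claim follows. \epf

So $\cX(A,C)$ is a smooth algebraic stack, and the maps above are finite and unramified on each component. We identify $\HH(\cX(A,C))$ with $\HH(\cX(A,0))$, componentwise. On $\cX(A,0)$, the pullback of the tangent complex of $\cX$ is graded by $A$. Its part of weight $\chi\ne0$ is a vector bundle $T_\chi$, with top Chern class $\epsilon_\chi$. Its part with weights in $C$ is the restriction of the tangent complex of $\cX(A,C)$. For a function $o:A\to\NN=\ZZ_{\ge0}$ we put $\epsilon^o=\prod_{\chi\ne0}\epsilon_\chi^{o(\chi)}$.

\begin{dfn}
{\rm A {\em marked monoid} is a finitely generated cancellative commutative monoid $B$ with an element ${\bf 1}$, subject to two conditions. There is a homomorphism $|\cdot|:B\to\QQ_{\ge0}$, positive on nonzero elements, with $|{\bf 1}|=1$. Every class $\chi$ in $A=B^{gp}/\ZZ{\bf 1}$ meets $B$. Morphisms are homomorphisms that preserve ${\bf 1}$.}
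\end{dfn}

The representatives of $\chi$ in $B$ form a set $\la\chi\ra+\NN{\bf 1}$. The initial marked monoid is $\NN$. The coproduct $B\sqcup B'$ is $B\times B'$ with the two marked elements identified. Its group is $A\oplus A'$, and $\la(\chi,\chi')\ra=\la\chi\ra+\la\chi'\ra$.

Since $\deg\in M$, we have $\sum\chi_i=0$. So $\sum_i\la\rho(\chi_i)\ra=\age(\rho){\bf 1}$ for some $\age(\rho)\in\NN$. The age is determined by the ranks of the $T_\chi$, so it is a locally constant function on $\cX(A,0)$. The part $\cX(A,0)^j$ of age $j$ is of finite type. We define
$$\cQ(B)=\bigoplus_{j\ge0}\HH\bigl(\cX(A,0)^j\bigr)(-j)[-2j].$$
Restriction to $\cX(A\oplus A',0)$ and cup product give a commutative and associative pairing $\boxtimes:\cQ(B)\otimes\cQ(B')\to\cQ(B\sqcup B')$.

Let $\phi:B\to B'$ be a morphism. We also write $\phi$ for the map $A\to A'$, and $\ker\phi\subset A$ for the kernel of the latter. The face $C_\phi=\{b\in B:\phi(b)=0\}$ consists of minimal representatives. So it embeds in $\ker\phi$, as a submonoid with no nonzero invertible elements. Define functions on $A$ by
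$$\phi\la\chi\ra=\la\phi\chi\ra+w_\phi(\chi){\bf 1},\qquad o_\phi=w_\phi-1_{\ker\phi\setminus C_\phi},$$
where $1_\Xi$ is the indicator function of a set $\Xi$. If $\chi\in\ker\phi$ and $w_\phi(\chi)=0$, then $\chi\in C_\phi$. Hence $o_\phi\ge0$. Using $i:\cX(A,C_\phi)\to\cX(A',0)$, we set
$$\phi_*:\cQ(B)\to\cQ(B'),\qquad\phi_*\alpha=i_*(\epsilon^{o_\phi}\alpha).$$
This morphism has degree zero, because $\sum_iw_\phi(\rho(\chi_i))=\age(\rho)-\age(\phi\rho)$.

\begin{prop}\label{functor}
{\rm The assignment $B\mapsto\cQ(B)$ is a functor, and $\boxtimes$ is natural. Consequently the map $B\sqcup B\to B$ makes $\cQ(B)$ a commutative, associative, unital algebra, and every $\phi_*$ is a homomorphism of algebras.}
\end{prop}

\pf Let $\phi:B\to B'$ and $\phi':B'\to B''$. By Proposition \ref{map}, the square
$$\begin{array}{ccc}
\cX(A,C_\phi)&\longrightarrow&\cX(A,C_{\phi'\phi})\\
{\scriptstyle i}\downarrow&&\downarrow{\scriptstyle i'}\\
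\cX(A',0)&\longrightarrow&\cX(A',C_{\phi'})
\end{array}$$
is cartesian. Its excess bundle has the class of $\bigoplus_{\chi\in\Xi}T_\chi$, where
$$\Xi=\{\chi\notin C_{\phi'\phi}:\ \phi\chi\in C_{\phi'}\setminus0\}.$$
For $\chi\in\Xi$ we have $o_\phi(\chi)=w_\phi(\chi)\ge1$, since otherwise $\phi\la\chi\ra=\la\phi\chi\ra$ would lie in $C_{\phi'}$. By the excess formula, the extension of $\phi_*\alpha$ to $\cX(A',C_{\phi'})$ is $i'_*(\epsilon^{o_\phi-1_\Xi}\alpha)$. The pullback of $\epsilon^{o_{\phi'}}$ is $\epsilon^{o_{\phi'}\circ\phi}$. By the projection formula, it remains to check that
$$o_{\phi'\phi}=o_\phi-1_\Xi+o_{\phi'}\circ\phi.$$
This holds because $w_{\phi'\phi}=w_\phi+w_{\phi'}\circ\phi$, and because $\ker(\phi'\phi)\setminus C_{\phi'\phi}$ is the disjoint union of $\ker\phi\setminus C_\phi$, $\Xi$ and $\phi^{-1}(\ker\phi'\setminus C_{\phi'})$.

For naturality, let $B''$ be any marked monoid. The square
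$$\begin{array}{ccc}
\cX(A\oplus A'',C_\phi)&\longrightarrow&\cX(A,C_\phi)\\
\downarrow&&\downarrow\\
\cX(A'\oplus A'',0)&\longrightarrow&\cX(A',0)
\end{array}$$
is cartesian. Its excess weights are the pairs $(\chi,\chi'')$ with $\chi\in\ker\phi\setminus C_\phi$ and $\chi''\ne0$. The indicator function of this set is exactly $o_{\phi\sqcup{\rm id}}(\chi,\chi'')-o_\phi(\chi)$. Hence $\phi_*\alpha\boxtimes\beta=(\phi\sqcup{\rm id})_*(\alpha\boxtimes\beta)$.

The remaining claims are formal properties of coproducts. The unit is $\CC_X\to\HH(\cX)=\cQ(\NN)\to\cQ(B)$. \epf

We now compute $\cQ(B)$ in a chart. Consider the monoid
$$\Gamma(B)=\Bigl\{b\in B^d:\ \sum_i\la m,e_i\ra b_i\in\ZZ{\bf 1}\ \mbox{for all}\ m\in M\Bigr\}.$$
Each $b\in\Gamma(B)$ has an image $\bar b=\sum|b_i|e_i\in K\cap N$. Let $F(B)$ be the semigroup ring of $\Gamma(B)$, with $[b]$ in degree $2\deg\bar b$. Let $F^{open}(B)$ be the ideal spanned by the $[b]$ with $\bar b\in K^{open}$. The ring $F(B)$ is a free module over $P=F(\NN)=\CC[h_1,\dots,h_d]$, and $M$ is a lattice of linear forms in $P$.

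\begin{prop}\label{stalk}
{\rm (a) The complex $\cQ(B)$ is the complexification of a pure complex of mixed Hodge modules of weight zero. It is a direct sum of shifted simple perverse sheaves.

(b) Its stalk at $x$ is $F(B)/MF(B)$, of Hodge type $(j,j)$ in degree $2j$. Its cohomology with support in $x$ is $F^{open}(B)/MF^{open}(B)$. The products are those of the semigroup ring, and $\phi_*[b]=[\phi(b)]$.}
\end{prop}

\pf (a) Kinjo \cite[Theorems 1.1 and 5.1]{Kin}, using \cite{Tub}, proves the following for a smooth finite type stack with affine diagonal and a good moduli space. The direct image of the constant sheaf on that space is pure, is the sum of its shifted perverse cohomology objects, and commutes with base change. The stack $\cX(A,0)^j$ is finite over $\cX$, so it has affine diagonal and a good moduli space finite over $X$. The claim follows.

(b) By contraction, the stalk is $\bigoplus_\rho H^*_G(V^{\rho,0})=\bigoplus_\rho H^*(BG)$, shifted by the ages. Over $U_K$ all our operations are equivariant for $\tilde G=(\CC^*)^d$, so we first replace $G$ by $\tilde G$. We have $H^*_{\tilde G}(V^{\rho,0})=P$, where $h_i$ is the class of $z_i=0$. Match the monomial $h^k$ in the summand $\rho$ with the element $b\in\Gamma(B)$ given by $b_i=\la\rho(\chi_i)\ra+k_i{\bf 1}$. This identifies $\bigoplus_\rho P$ with $F(B)$. In $\phi_*$, the Gysin map and the Chern classes together contribute $\prod h_i^{w_\phi(\rho(\chi_i))}$, so $\phi_*[b]=[\phi(b)]$. The product is also as stated. Returning to $G$ means dividing by $M$.

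Let $V_0\subset V$ be the preimage of $0\in U_K$. Cohomology with support in $x$ is the sum of the groups $H^*_G(V^{\rho,0},V^{\rho,0}\setminus V_0)$. These lie in even degrees, because the stalks do and each summand in (a) is a shift of a polarizable, hence self-dual, Hodge module. So the spectral sequence of the torus $\tilde G/G$ degenerates, and these groups are the corresponding $\tilde G$-equivariant groups modulo $M$.

To compute the latter, put $I_\rho=\{i:\rho(\chi_i)\ne0\}$, and let $O_I$ be the $\tilde G$-orbit on which exactly the $z_i$ with $i\in I$ vanish. Then $V^{\rho,0}\cap V_0$ is the union of the $O_I$ with $I\supset I_\rho$ such that $\{e_i\}_{i\in I}$ lies in no proper face of $K$. Each orbit contributes only in even degrees, with Poincar\'e series $t^{|I\setminus I_\rho|}/(1-t)^{|I|}$. This series counts the monomials $h^k$ with $I_\rho\cup{\rm supp}(k)=I$. Every such monomial is a multiple of the class of $\overline{O_I}$, so it is in the image of the relative group in $P$. By comparing dimensions, the relative group maps isomorphically onto the span of these monomials. The sum of these spans over $\rho$ is $F^{open}(B)$. The inclusion into $F(B)$ and the reduction modulo $M$ commute with all the operations. \epf

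\section{The String Complex}

Fix a nondegenerate $a\in H^0(X,\cK)$. Choose $L$ so that, in every chart, each $n\in K\cap N$ is a combination of the $e_i$ with coefficients in $\frac1L\NN$. This is possible because only finitely many cones occur. Put
$$B_k=\bigl(\tfrac1L\NN\bigr)^{k+1},\qquad{\bf 1}=(1,\dots,1),$$
with group $A_k$, and let $|\cdot|$ be the mean of the coordinates. An element of $\Gamma(B_k)$ is a sequence $(\gamma_0,\dots,\gamma_k)$ of elements of one of the finite nonempty sets
$$\Gamma_n=\Bigl\{\gamma\in\bigl(\tfrac1L\NN\bigr)^d:\ \sum\gamma_ie_i=n\Bigr\},\qquad n\in K\cap N.$$

For $0\le j\le k$, let $d_j:B_k\to B_{k-1}$ omit the $j$-th coordinate. The homomorphism $\lambda_j(\beta)=|\beta|-|d_j\beta|$ descends to $A_k$. A point of $\cX(A_k,0)$ is a map $B\Spec\CC[A_k]\to\cX$, and $a$ pulls back along it to a class in $A_k\otimes\CC$. This class is a locally constant function, equal to $\rho(a)$ in a chart. Put $c_j=\exp(2\pi\ii\,\lambda_j(\rho(a)))$ and
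$$\partial=\sum_{j=0}^k(-1)^jd_{j*}\circ c_j:\ \cQ(B_k)\to\cQ(B_{k-1}).$$
The scalar attached to a composition of two of these maps depends only on the two omitted coordinates. So Proposition \ref{functor} gives $\partial^2=0$, as for a simplicial complex. In the same way, $\partial$ preserves the summands $\cQ_k\subset\cQ(B_k)$ on which the symmetric group acts by the sign character. We obtain a complex
$$\cdots\to\cQ_2\to\cQ_1\to\cQ_0$$
in the derived category of $X$, regarded as an additive category. The next lemma allows us to split it globally by looking at stalks.

\begin{lem}\label{split}
{\rm Let $\cQ_\bullet$ be such a complex, in which each term is a direct sum of shifted simple perverse sheaves, bounded below and with finitely many summands in each degree. Suppose that for every $x$ the complex of graded vector spaces $\cH^*(\cQ_\bullet)_x$ is exact at all $k>0$. Then $\cQ_\bullet$ is the direct sum of a contractible complex and a single object placed at $k=0$.}
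\end{lem}

\pf By semisimplicity, we can decompose $\cQ_1$ and $\cQ_0$ into two summands each, so that on perverse cohomology $\partial$ is the sum of an isomorphism and zero. The first component of $\partial$ is then itself an isomorphism. Gaussian elimination splits it off, and the remaining differential vanishes on perverse cohomology. Repeat this for $k=2,3,\dots$; each term changes at most twice. We may thus assume that all differentials vanish on perverse cohomology, and we must show that $\cQ_k=0$ for $k>0$.

Suppose not. Among the supports of the simple summands of these $\cQ_k$, choose one, $W$, of maximal dimension $w$. Let $x$ be a very general point of $W$. For $k>0$, only summands ${\mathcal P}[-i]$ with support $W$ contribute to the stalk at $x$, and each contributes in degree $i-w$ only. A component ${\mathcal P}[-i]\to{\mathcal P}'[-i']$ of $\partial$ vanishes for $i<i'$ because there are no negative Ext groups, and for $i=i'$ by assumption. For $i>i'$ it vanishes on stalk cohomology at $x$, since $\cH^{i-i'-w}({\mathcal P}')$ has support of dimension less than $w$. So all differentials vanish on stalks at $x$. This contradicts exactness. \epf

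\begin{prop}\label{S}
{\rm The complex $\cQ_\bullet$ is the direct sum of a contractible complex and the cokernel $\cS$ of $\cQ_1\to\cQ_0$. The product of $\cQ_0$ descends to $\cS$. We have $\cH^*(\cS)=\cA$ as sheaves of algebras, with $\cA^j$ in degree $2j$, and $H^*_{\{x\}}(\cS)=R^{open}/ZR^{open}$ as a module over $R/ZR$.}
\end{prop}

\pf In a chart, represent $a$ by $(a_i)$ and put $c(b)=\exp(2\pi\ii\sum a_i|b_i|)$. Let $F_k$ be the sign part of $F(B_k)$. By Proposition \ref{stalk}, the stalk of $\cQ_\bullet$ is $F_\bullet/MF_\bullet$, where
$$\partial[b]=\sum_j(-1)^j\frac{c(b)}{c(d_jb)}[d_jb].$$
In terms of the elements $[b]/c(b)$, the complex $F_\bullet$ is the sum over $n$ of the oriented chain complexes of the simplices with vertex sets $\Gamma_n$. So it is a free resolution of $R$ over $P$, with augmentation the ring homomorphism $[\gamma]\mapsto c(\gamma)x^{\bar\gamma}$. Likewise $F^{open}_\bullet$ resolves $R^{open}$.

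The augmentation sends $m\in M\subset P$ to $Z_m$. Since $P$ is free over ${\rm Sym}\,M_\CC$, the homology of $F_\bullet/MF_\bullet$ is the Koszul homology of $Z$ on $R$. By nondegeneracy it is $R/ZR$, concentrated at $k=0$. So Lemma \ref{split} applies.

A split cokernel is preserved by every additive functor, which gives the stalks and the cohomology with supports. The stabilizer of the closed point over a nearby point in the orbit of $\theta$ is the subgroup of $G$ acting trivially on the $z_i$ with $e_i\notin\theta$. Restriction to this point therefore kills exactly the $[\gamma]$ with $\bar\gamma\notin\theta$. Thus $\cH^*(\cS)=\cA$.

It remains to treat the product $\mu$. The maps $d_{0*}c_0$ and $d_{1*}c_1$ from $\cQ(B_1)$ to $\cQ_0$ are homomorphisms of algebras, because $\rho(a)$ is additive in $\rho$. The diagonal $B_0\to B_1$ gives a common section $\sigma$. Hence $\mu\circ(\partial\otimes1)=\partial\circ\mu\circ(1\otimes\sigma)$. The map $\partial$ on $\cQ(B_1)$ factors through the sign part $\cQ_1$. So the composition $\cQ_0\otimes\cQ_0\to\cQ_0\to\cS$ kills $\partial\otimes1$, and by symmetry $1\otimes\partial$. As the cokernel is split, the composition factors uniquely through $\cS\otimes\cS$. The algebra axioms descend for the same reason. \epf

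Replacing $L$ by a multiple gives a homomorphism of the algebras $\cS$ that is an isomorphism on stalks. So $\cS$ does not depend on $L$. We define
$$H^*_\st(X)=H^*(X,\cS),\qquad H^*_{\st,c}(X)=H^*_c(X,\cS).$$

\section{Poincar\'e Duality and Hodge Numbers}

The monodromy along a stratum permutes the weights $\chi_i$, which generate $\hat G$. So the cohomology sheaves of $\cQ_k$ and $\cS$ have finite monodromy along $X_\alpha$. For a local system ${\mathcal L}$ with finite monodromy, taken of type $(0,0)$, let $E(X_\alpha,{\mathcal L})$ be the $E$-polynomial of $H^*_c(X_\alpha,{\mathcal L})$. It is additive in ${\mathcal L}$. Let $\cR^j_\alpha\subset\cA^j|_{X_\alpha}$ be the image of $R^{open}/ZR^{open}\to R/ZR$ in degree $j$, formed for the transversal cone $K_0$. We normalize intersection complexes to have their local system in degree zero.

We put $t=uv$ and recall Batyrev's function \cite{Bat}. If $f:Y\to X$ is a resolution whose exceptional divisors $D_j$ have simple normal crossings and log discrepancies $\nu_j$, then
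$$E_\st(X)=\sum_JE(D_J^\circ)\prod_{j\in J}\frac{t-1}{t^{\nu_j}-1}=\sum_JE(D_J)\prod_{j\in J}\Bigl(\frac{t-1}{t^{\nu_j}-1}-1\Bigr).$$
Here $D_J=\bigcap_{j\in J}D_j$, and $D_J^\circ$ is its part outside the other $D_j$.

\begin{thm}\label{main}
{\rm Let $X$ be a variety of dimension $r$ with Gorenstein toroidal singularities. Let $\cE$ be any set of crepant exceptional divisors, and let $a$ be a nondegenerate consistent choice of coefficients. Then the commutative algebra $\cS$ has the following properties.

(a) Its cohomology sheaf is $\cA$, and its cohomology with support in a point is $R^{open}/ZR^{open}$.

(b) ({\em Poincar\'e Duality}\/) The product and a canonical trace identify $\cS[r]$ with its Verdier dual. In particular the pairing
$$H^i_\st(X)\times H^{2r-i}_{\st,c}(X)\to H^{2r}_{\st,c}(X)=\CC$$
is perfect.

(c) There is an isomorphism $\cS\cong\bigoplus_{\alpha,j}IC(\overline{X_\alpha},\cR_\alpha^j)[-2j]$.

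(d) ({\em Purity}\/) If $X$ is complete, there is a decomposition $H^i_\st(X)=\bigoplus_{p+q=i}H^{p,q}_\st(X)$ compatible with the product, and
$$\sum_{p,q}(-1)^{p+q}\dim H^{p,q}_\st(X)\,u^pv^q=\sum_{\alpha,j}E(X_\alpha,\cA^j)\,t^j=E_\st(X).$$}
\end{thm}

\pf Part (a) is in Proposition \ref{S}. It shows that $\cS$ is bounded and is the constant sheaf on the smooth locus.

(b) Along a stratum of codimension $c>0$, the sheaf $\cA^j$ vanishes for $j\ge c$. So the singular locus contributes to compactly supported cohomology of $\cS$ only in degrees at most $2r-2$. For every open $W\subset X$ we get $H_c^{2r}(W,\cS)=H_c^{2r}(W^{smooth},\CC)$. By Verdier duality, integration over the smooth locus defines a morphism from $\cS[2r]$ to the dualizing complex. Together with the product, it gives a morphism from $\cS[r]$ to its dual.

On stalks at $x$, this morphism is given by the pairing
$$\cH^i(\cS)_x\times H^{2r-i}_{\{x\}}(\cS)\to H^{2r}_{\{x\}}(\cS)\to\CC.$$
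The last map is nonzero, because $H^{2r}_{\{x\}}(\cS)=H^{2r}_c(W,\cS)$ for a small conical neighborhood $W$. By (a), this is the pairing of Proposition \ref{local}. So the morphism is an isomorphism on all stalks.

(c) As a summand of $\cQ_0$, the complex $\cS$ is a sum of shifted intersection complexes. Near a point of a stratum it is pulled back from $U_{K_0}$. So each summand is the intersection complex of a local system on a stratum. Let $\iota$ be the inclusion of $X_\alpha$. On cohomology sheaves, $\iota^!\to\iota^*$ is an isomorphism for summands with support $\overline{X_\alpha}$, and is zero for the others by the support conditions. By Proposition \ref{stalk} for $U_{K_0}$, this map for $\cS$ is induced by $R^{open}\subset R$. The formula follows.

(d) By Proposition \ref{stalk}(a), $H^i(X,\cQ_k)$ is pure of weight $i$. The differentials and the product are $\CC$-linear combinations of morphisms of Hodge structures, since they are built from Gysin maps, restrictions and Chern classes. By Proposition \ref{S}, $H^i(X,\cQ_\bullet)$ is a resolution of $H^i_\st(X)$. The quotient therefore inherits a multiplicative bigrading.

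The resolution is finite for each $i$, because $\cH^{2j}(\cQ_k)=0$ once $k\ge|\Gamma_n|$ for all $n$ of degree at most $j$. The local system $\cH^{2j}(\cQ_k)|_{X_\alpha}$ has type $(j,j)$. By additivity of $E$-polynomials, the left side of (d) equals
$$\sum_{\alpha,j,k}(-1)^kE\bigl(X_\alpha,\cH^{2j}(\cQ_k)\bigr)t^j=\sum_{\alpha,j}E(X_\alpha,\cA^j)\,t^j.$$

To compare with $E_\st$, take for $f$ a projective resolution that commutes with smooth morphisms and has a simple normal crossing divisor over the singular locus \cite[Theorem 3.36]{Kol}. By functoriality, in each chart it is toric, given by a fan $\Sigma$ invariant under all automorphisms of $(N,K)$, and it is locally a product along the strata. In a chart at $x$, each $D_J$ is a disjoint union of smooth toric varieties that are projective over affine ones. The cohomology of such a variety equals that of its fiber over $x$, and is generated by the classes of toric divisors \cite[Section 2]{HS}. In particular it has type $(i,i)$ in degree $2i$. So it suffices to prove, for each loop $\ell$ in a stratum based at $x$, that
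\begin{equation}\label{trace}
\sum_jt^j{\rm tr}(\ell\,|\,\cA^j_x)=\sum_{J,i}t^i\,{\rm tr}\bigl(\ell\,|\,H^{2i}(D_J\cap f^{-1}x)\bigr)\prod_{j\in J}\Bigl(\frac{t-1}{t^{\nu_j}-1}-1\Bigr).
\end{equation}

We first replace $\ell$ by an automorphism of $K$. Apply Proposition \ref{stack} to the set of all exceptional divisors of $f$, which contains $\cE$. It gives a group $\hat G'=\ZZ^{d'}/M$, with weights indexed by the rays of $\Sigma$. The loop acts on $\hat G'$ and preserves the multiset of weights. It also permutes the local branches of each $D_j$, compatibly with their weights. Extend this to a permutation of all the rays that induces the given action on $\hat G'$. The permutation preserves $M\subset\ZZ^{d'}$, so it comes from an automorphism $g$ of $(N,K)$.

The action of $\ell$ on $\cA_x$ is determined by its action on the quotient $\hat G$ of $\hat G'$, since $\cA_x$ is a quotient of $\bigoplus_\rho H^*(BG)$. Its action on $H^*(D_J\cap f^{-1}x)$ is determined by its action on the branches and on the divisor classes $\hat G'$. So we may replace $\ell$ by $g$ on both sides of (\ref{trace}).

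The class of $a$ at $x$ is $g$-invariant, and by averaging we can make $(a_i)$ invariant. Then $g$ acts on $R$ by permuting monomials. By the Koszul resolution, the left side of (\ref{trace}) is
\begin{equation}\label{left}
\det(1-tg)\sum_{n\in K\cap N,\ gn=n}t^{\deg n}.
\end{equation}

On the right side, pass back to the open strata $D_J^\circ$ and decompose $f^{-1}x$ into torus orbits. Only cones $\tau\in\Sigma$ that meet $K^{open}$ and satisfy $g\tau=\tau$ contribute. If $N_\tau$ is the lattice spanned by $\tau$, the contribution is
$$\det(t-g\,|\,N/N_\tau)\prod_e\frac{t-1}{t^{\deg e}-1},$$
where $e$ runs over the generators of the exceptional rays of $\tau$. Each such $e$ is fixed by $g$, because different branches of the smooth divisor $D_j$ are disjoint. The other generators of $\tau$ have degree one. Since $\tau$ is unimodular, the contribution equals $\det(t-g)\sum t^{-\deg n}$, summed over the $g$-fixed lattice points in the relative interior of $\tau$. So the right side of (\ref{trace}) is the rational function
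$$\det(t-g)\sum_{n\in K^{open}\cap N,\ gn=n}t^{-\deg n}.$$
Let $\delta$ be the rank of the fixed lattice of $g$. Then $\det(t-g)=(-1)^\delta\det(1-tg)$. By Stanley's reciprocity \cite{Sta} for the fixed cone, the last sum is $(-1)^\delta$ times the sum in (\ref{left}). This step is familiar from equivariant Ehrhart theory \cite{Stp}. It proves (\ref{trace}) and the theorem. \epf

\begin{rem}
{\rm For $X=U_K$, contraction gives $H^*_\st(X)=R/ZR$ and $H^*_{\st,c}(X)=R^{open}/ZR^{open}$, and (b) is Borisov's duality. If $\cA$ is constant along the strata, the middle term of (d) is the polynomial $\sum_\alpha E(X_\alpha)S_{K_\alpha}(uv)$ of Batyrev and Dais, where $K_\alpha$ is the cone of $X_\alpha$. In that case (c) gives the graded vector space proposed in \cite{BM}. The Hodge structure in (d) is a complex one in general. It is defined over $\RR$ when $a$ is purely imaginary, since the $c_j$ are then real.}
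\end{rem}

\section{Relation to Crepant Resolutions and Other Comments}

Suppose that all cones are simplicial and $\cE$ is empty. Then $\cK=0$, the choice $a=0$ is nondegenerate, and each $\Gamma_n$ has one element. So $\cS=\cQ_0$, and $\cX(A_0,0)$ is the inertia stack of the orbifold $\cX$. The class $\epsilon^{o_\phi}$ for $\phi:B_0\sqcup B_0\to B_0$ is the usual obstruction class for abelian stabilizers, as in \cite{BCS}. Thus $H^*_\st(X)$ is the Chen--Ruan ring. Crepant resolutions appear as limits, in agreement with Borisov's reading of the $a_i$ as K\"ahler parameters.

\begin{prop}\label{crepant}
{\rm Let $f:Y\to X$ be a projective crepant resolution, $\cE$ the set of its exceptional divisors, and $\psi\in H^0(X,\cK)$ the class of an $f$-ample divisor. Then $a=\tau\psi$ is nondegenerate for ${\rm Im}\,\tau\gg0$. As ${\rm Im}\,\tau\to\infty$, the quotient rings $H^*_\st(X)$ of $H^*(X,\cQ_0)$ converge to $H^*(Y,\CC)$, in the sense that their ideals converge in the Grassmannian in each degree.}
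\end{prop}

\pf In a chart, the ample divisor is equivalent to some $\sum\psi_iD_i$. So $Y$ is toric there, given by a regular unimodular triangulation with vertices $e_i$. It is the semistable open substack of $\cX$, on which the set $\{i:z_i=0\}$ is a simplex. The function $\psi(\gamma)=\sum\psi_i\gamma_i$ has a unique minimum $\gamma^n$ on $\Gamma_n$. This is the only element whose support is a simplex, and it is integral.

Put $s=\exp(2\pi\ii\tau/L)$ and $c'(\gamma_0,\dots,\gamma_k)=s^{L\max_j\psi(\gamma_j)}$. The ratio $c'/c$ is symmetric and depends only on $\rho(\psi)$. So it is a global locally constant function, equal to $1$ for $k=0$. Rescaling by it, we may use $c'$ in place of $c$. The new differential $\partial_s$ is a polynomial in $s$ on each component.

At $s=0$, adding the vertex $\gamma^n$ is a homotopy that contracts the part of $F_\bullet$ over $n$ to $\CC[\gamma^n]$. So $F_\bullet$ resolves the Stanley--Reisner ring of the triangulation. A basis of $M$ is a regular sequence on this ring, with quotient $H^*(f^{-1}x)$ by \cite[Section 2]{HS}. Lemma \ref{split} gives a split cokernel $\cS_0$.

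The stabilizers of $Y$ are trivial, so restriction $\cQ_0\to f_*\CC_Y$ is a homomorphism of algebras. We claim that it kills $\partial_0$. Consider a component of $\cX(A_1,0)$, with local generator $(\gamma_0,\gamma_1)$. If $\gamma_0=\gamma_1$, the two terms of $\partial_0$ cancel. Otherwise a surviving term retains some $\gamma\ne\gamma^n$. It is a Gysin map from the locus where $z_i=0$ for all $i\in{\rm supp}(\gamma)$, and this locus misses $Y$. The claim follows. The resulting morphism $\cS_0\to f_*\CC_Y$ is an isomorphism on stalks.

Since $H^{2r}(f^{-1}x)=0$, semicontinuity gives $(R/ZR)_r=0$ for small $s\ne0$. Every monomial of larger degree is a multiple of one of degree $r$. So $R/ZR$ is finite-dimensional, and $a$ is nondegenerate because $R$ is Cohen--Macaulay. Finally, the finite complex $H^i(X,\cQ_\bullet)$ is exact at $k>0$ for $s=0$. Hence the ranks of its differentials are constant near $s=0$, and the images of $\partial_s$ converge to the kernel of the restriction to $Y$. \epf

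Nondegenerate consistent choices also exist in many cases with no crepant resolution. If the singularities are isolated, $\cK$ is supported on a finite set and a generic section works. If $X$ is a toroidal embedding without self-intersection, take $\cE$ empty and a generic linear combination of the boundary components. This covers all Gorenstein toric varieties and nondegenerate complete intersections in them.

It is natural to ask for a theory on all $X$, with no hypothesis on the coefficients. There is none, for either version of the Hodge numbers.

\begin{prop}
{\rm There is a projective fourfold with Gorenstein toroidal singularities for which $E_\st$ is not a polynomial and the polynomial of Batyrev and Dais violates Poincar\'e duality.}
\end{prop}

\pf Let $Q\subset{\bf P}^4$ be the cone $y_1y_2=y_3y_4$, and let $C$ be an elliptic curve. Put $X=(Q\times C)/(\ZZ/2)$, where the involution exchanges $y_1$ and $y_2$ and translates $C$ by a point of order two. The action is free, so $X$ has one curve of conifold points. The involution exchanges the two rulings of the quadric surface and acts trivially on $H^*(C)$.

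Put $e=(1-u)(1-v)$. The smooth locus has $E$-polynomial $e\,t(1+t+t^2)$. The blowup of the singular curve has an exceptional divisor with $E$-polynomial $e(1+t+t^2)$ and log discrepancy $2$. Therefore
$$E_\st(X)=e\,\frac{(1+t+t^2)^2}{1+t}.$$
Since $S_K(t)=1+t$ for the conifold, the polynomial of Batyrev and Dais is $e(1+2t+t^2+t^3)$, which is not symmetric. \epf

In this example the monodromy acts by $-1$ on $\hat G=\ZZ$. So the only consistent choice is $a=0$, and it is degenerate. We do not know a combinatorial criterion for the existence of a nondegenerate choice. It would also be interesting to extend the flat connections of \cite{Bor3} to the rings $H^*_\st(X)$ as $a$ varies.

\begin{thebibliography}{99}

\bibitem{Bat2} V. Batyrev, {\em Quantum cohomology rings of toric manifolds}, Ast\'erisque 218 (1993).

\bibitem{Bat} V. Batyrev, {\em Stringy Hodge numbers of varieties with Gorenstein canonical singularities}, arXiv:alg-geom/9711008.

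\bibitem{BD} V. Batyrev, D. Dais, {\em Strong McKay correspondence, string-theoretic Hodge numbers and mirror symmetry}, Topology 35 (1996), 901--929.

\bibitem{BS} D. Bayer, B. Sturmfels, {\em Cellular resolutions of monomial modules}, J. Reine Angew. Math. 502 (1998).

\bibitem{Bor} L. Borisov, {\em String cohomology of a toroidal singularity}, arXiv:math/9802052.

\bibitem{Bor2} L. Borisov, {\em Vertex algebras and mirror symmetry}, Comm. Math. Phys. 215 (2001).

\bibitem{Bor3} L. Borisov, {\em On stringy cohomology spaces}, Duke Math. J. 163 (2014), 1105--1126.

\bibitem{BCS} L. Borisov, L. Chen, G. Smith, {\em The orbifold Chow ring of toric Deligne--Mumford stacks}, J. Amer. Math. Soc. 18 (2005).

\bibitem{BM} L. Borisov, A. Mavlyutov, {\em String cohomology of Calabi--Yau hypersurfaces via mirror symmetry}, Adv. Math. 180 (2003).

\bibitem{CR} W. Chen, Y. Ruan, {\em A new cohomology theory of orbifold}, Comm. Math. Phys. 248 (2004).

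\bibitem{GS} A. Geraschenko, M. Satriano, {\em Toric stacks I: The theory of stacky fans}, arXiv:1107.1906.

\bibitem{GHK} R. Goldin, T. Holm, A. Knutson, {\em Orbifold cohomology of torus quotients}, Duke Math. J. 139 (2007).

\bibitem{HL} D. Halpern-Leistner, {\em On the structure of instability in moduli theory}, arXiv:1411.0627.

\bibitem{HS} T. Hausel, B. Sturmfels, {\em Toric hyperk\"ahler varieties}, Doc. Math. 7 (2002).

\bibitem{HSU} J. Huang, M. Satriano, J. Usatine, {\em A cohomological interpretation for stringy Hodge numbers}, arXiv:2602.19344.

\bibitem{Kin} T. Kinjo, {\em Decomposition theorem for good moduli morphisms}, arXiv:2407.06160.

\bibitem{Kol} J. Koll\'ar, {\em Lectures on Resolution of Singularities}, Ann. of Math. Studies 166, Princeton, 2007.

\bibitem{KS} M. Kontsevich, Y. Soibelman, {\em Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. 5 (2011).

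\bibitem{Sat} M. Satriano, {\em Canonical Artin stacks over log smooth schemes}, arXiv:0911.2059.

\bibitem{SU} M. Satriano, J. Usatine, {\em A counter-example to Batyrev's conjecture on the non-negativity of stringy Hodge numbers}, arXiv:2607.19184.

\bibitem{Sta} R. Stanley, {\em Combinatorial reciprocity theorems}, Adv. Math. 14 (1974).

\bibitem{Stp} A. Stapledon, {\em Equivariant Ehrhart theory}, Adv. Math. 226 (2011).

\bibitem{Tub} S. Tubach, {\em Mixed Hodge modules on stacks}, arXiv:2407.02256.

\end{thebibliography}

\end{document}
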